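\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbf E}
\def\Prob{\mathbf P}
\def\F{\mathcal F}

\begin{document}

\title[Quasimorphisms, growth, and the central limit theorem]{Quasimorphisms, growth, and the central limit theorem in acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an acylindrically hyperbolic group with an arbitrary finite symmetric generating set. We show that every unbounded quasimorphism on $G$, evaluated at a uniformly random element of word length $n$, satisfies a central limit theorem with positive variance and with the optimal error $O(n^{-1/2})$. No automatic structure or H\"older regularity is assumed. The theorem holds for a larger class of functions, which contains word length in any other generating set and all bicombable functions on hyperbolic groups.

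We also show that $G$ has purely exponential growth. More precisely, the sphere of radius $n$ has $(c_n+O(\rho^n))\lambda^n$ elements, where $c_n\ge1$ is periodic and $\rho<1$. The results apply to every Cayley graph of a mapping class group of genus at least two and of $\mathrm{Out}(F_k)$, $k\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the distribution of a function on a finitely generated group over a large sphere in a Cayley graph. Calegari and Fujiwara \cite{CF} proved that on a word-hyperbolic group this distribution is asymptotically Gaussian for every \emph{bicombable} function, when the sphere is weighted by a Patterson--Sullivan measure. Their main examples are counting quasimorphisms and word length in a second generating set. Finite automata enter their theorem twice: one enumerates the geodesics, and another computes the function.

Neither automaton is available for most quasimorphisms. There are only countably many bicombable functions, while a non-elementary hyperbolic group carries a space of quasimorphisms of uncountable dimension. The same abundance of quasimorphisms is found in all \emph{acylindrically hyperbolic} groups \cite{Osin}. This class includes the non-elementary hyperbolic and relatively hyperbolic groups, most mapping class groups, and $\mathrm{Out}(F_k)$, and its members need not have any regular language of geodesics.

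We dispense with both automata. Let $G$ be acylindrically hyperbolic, and let $S$ be any finite symmetric generating set. We work with a vector space of functions on $G$ that we call \emph{tame}. Tame functions include
\begin{enumerate}
\item all quasimorphisms;
\item word length with respect to any finite generating set;
\item all bicombable functions, if $G$ is hyperbolic;
\item displacement in an action on a hyperbolic space with a loxodromic WPD element, such as the action of a mapping class group on the curve graph.
\end{enumerate}

\medskip

Our main result is Theorem~\ref{main}. Let $\overline\phi_n$ be the value of a tame function $\phi$ at a uniformly random element of the sphere $G_n$ of radius $n$. Then there are constants $E$ and $\sigma\ge0$ such that $\overline\phi_n$ has mean $nE+O(1)$ and variance $n\sigma^2+O(\sqrt n)$. If $\sigma>0$, then
$$\sup_{x\in\R}\left|\Prob\left(\frac{\overline\phi_n-nE}{\sigma\sqrt n}\le x\right)-\Phi(x)\right|=O\left(\frac1{\sqrt n}\right),$$
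where $\Phi$ is the standard normal distribution function. This rate cannot be improved. For a quasimorphism we have $E=0$, and $\sigma>0$ exactly when $\phi$ is unbounded.

The proof requires precise knowledge of $|G_n|$. We show (Theorem~\ref{pure} and Corollary~\ref{asymptotic}) that
$$|G_n|=(c_n+O(\rho^n))\,\lambda^n$$
with $c_n\ge 1$ periodic and $\rho<1$. The bound $|G_n|=O(\lambda^n)$ is due to Coornaert \cite{Coornaert} for hyperbolic groups, and to Yang \cite{Yang} when the Cayley graph has a strongly contracting element. Ding and Yang \cite{DY1} obtained it up to a polynomial factor for mapping class groups, and up to a subexponential factor in general. They record the bound itself as open in \cite{DY1,DY2}.

\medskip

The proof has three steps. First, a ping-pong argument in a quasi-tree bounds the growth. Second, we cut geodesic words at the places from which they make linear progress in the quasi-tree in both directions. The pieces label the edges of a digraph with finitely many vertices and countably many edges, and long edges are exponentially rare. This replaces Cannon's automaton \cite{Cannon}. Third, we prove a Berry--Esseen theorem for functions of independent random words that are additive only up to a bounded error. Repeated halving would lose a factor $\log n$ in the third cumulant. We remove this loss by splitting a word where the function is largest.

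Several ideas come from elsewhere. The connectors of Lemma~\ref{connector} are a form of Yang's extension lemma \cite{Yang}. The use of acylindricity to control word geodesics, and the dyadic decomposition of an almost additive function, follow Mathieu and Sisto \cite{MS}. Proposition~\ref{gap} is due to Ding and Yang \cite{DY2}; we include a short proof. Our cuts are modelled on the cone points of Ornstein--Zernike theory \cite{CIV}, and the splitting at the maximum is modelled on the Wiener--Hopf factorization \cite{Feller}. The analysis of the components of the digraph, and their comparison by means of typical words, adapt the strategy of \cite{CF}.

\medskip

The closest earlier limit theorem is Cantrell's \cite{Cantrell}. It treats the uniform measure on spheres with error $O(n^{-1/2})$, for hyperbolic groups and for functions that are Lipschitz on both sides and have a H\"older derivative along a combing. These functions are tame. The case of H\"older quasimorphisms on free groups goes back to Horsham and Sharp \cite{HS}. Central limit theorems for arbitrary quasimorphisms were proved by Bj\"orklund and Hartnick \cite{BH} along random walks, and by Carrasco and Rodriguez-Hertz \cite{CRH} for Markov measures on subshifts. Gekhtman, Taylor and Tiozzo \cite{GTT} proved a counting central limit theorem, without a rate, for displacement in hyperbolic spaces. They allow some non-hyperbolic groups, but need a biautomatic geodesic combing. Counting large deviation bounds for quasimorphisms on right-angled groups with their standard generators appear in \cite{CCCR}. To our knowledge, the rate $O(n^{-1/2})$ for arbitrary quasimorphisms is new even for free groups.

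\medskip

In \S\ref{geometry} we collect the geometric lemmas, and in \S\ref{tamesec} we introduce tame functions. Growth and the digraph are treated in \S\ref{growthsec}. The probabilistic argument is in \S\ref{probsec}, and uses no group theory. We prove the main theorem in \S\ref{mainsec} and discuss its limits in \S\ref{scope}.

\section{Groups and quasi-trees}\label{geometry}

\subsection{Acylindrically hyperbolic groups}

Throughout, $G$ is an acylindrically hyperbolic group with a finite symmetric generating set $S$, word length $|\cdot|$ and word metric $d_S$. A \emph{path} is an edge path in the Cayley graph. For a word $w$ we write $w_s$ for the prefix of length $s$, and $w[s,t]$ for the subword between times $s$ and $t$. A word also stands for the path it spells from $1$ and for the element it represents. The letters $C$, $c>0$ and $\rho\in(0,1)$ denote constants that may change from line to line.

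\begin{theorem}[Balasubramanya \cite{Bal}]
The group $G$ has a non-elementary acylindrical action on a graph $X$ that is quasi-isometric to a tree.
\end{theorem}

Fix such an action and a base point $o$. Scale the metric $d$ of $X$ so that $\|g\|:=d(o,go)\le|g|$. When we measure in $X$, we write $g$ for $go$. The Gromov product in $X$ is $(x|y)_z$, and $(x|y)$ means $(x|y)_o$. There is $\delta\ge1$ for which the following hold.
\begin{enumerate}
\item[(H)] $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$.
\item[(B)] For any $z\in X$, every path from $g$ to $h$ has a vertex within distance $(g|h)_z+\delta$ of $z$.
\item[(A)] For each $\epsilon$ there are $\ell(\epsilon)$ and $N(\epsilon)$ such that, if $d(x,y)\ge\ell(\epsilon)$, then for any $x',y'$ at most $N(\epsilon)$ elements $g$ satisfy $d(gx,x')\le\epsilon$ and $d(gy,y')\le\epsilon$.
\end{enumerate}
These express hyperbolicity, the bottleneck property of quasi-trees \cite{Manning}, and acylindricity.

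\begin{lemma}\label{connector}
There is $c_0$ such that for every large $\ell$ there is a finite set $F\subset G$, with $\|f\|\ge\ell$ for $f\in F$, that has the following property. For all $x,y\in X$ some $f\in F$ satisfies
$$(x|f)\le c_0,\qquad (f^{-1}|y)\le c_0,\qquad (x|fy)\le c_0+\delta.$$
If $G$ is hyperbolic, then given also $g,h\in G$ we can require $|gfh|\ge|g|+|h|-C$.
\end{lemma}
\begin{proof}
Take five pairwise independent loxodromic elements \cite[Theorem~1.1]{Osin}. Gromov products between powers of different ones are at most some constant $c_0-\delta$. Let $F$ consist of a high power of each. By (H), each of the first two inequalities fails for at most one $f$. Together they imply the third by (H), since $(f|fy)=\|f\|-(f^{-1}|y)$ is large. If $G$ is hyperbolic, the five elements are independent in the Cayley graph too, and the same argument there excludes at most two more.
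\end{proof}

\subsection{Crossing a segment}

A path \emph{crosses} a geodesic segment $I\subset X$ if it comes within $3\delta$ of both ends of $I$. If $z\in[o,x]$ and $d(o,z)\le(x|g)$, then $(o|g)_z\le\delta$ by (H). So by (B),
\begin{equation}\label{shadow}
\text{if $(x|g)\ge r$, every path from $1$ to $g$ crosses $I(x,r)$,}
\end{equation}
where $I(x,r)$ is the part of $[o,x]$ between distances $r/2$ and $r$ from $o$.

\begin{lemma}\label{crossing}
There is $\ell_0$ such that for every $K$ there is $R$ with the following property. Let $I$ be a segment of length $|I|\ge\ell_0$, and consider the paths of length at most $K|I|$ that cross $I$.
\begin{enumerate}
\item Some set of at most $R|I|$ elements of $G$, all within $3\delta$ of $I$, meets every such path.
\item Any two such paths have vertices $g,g'$ within $3\delta$ of $I$ with $d_S(g,g')\le R$.
\end{enumerate}
\end{lemma}
\begin{proof}
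Put $\ell=\ell(6\delta)+10\delta$ and $\ell_0=4\ell$. Mark points $z_0,\dots,z_k$ on $I$ at spacing $\ell$, starting at one end, with $k=\lfloor|I|/\ell\rfloor-1\ge|I|/2\ell$. After truncating and perhaps reversing a path $p$, we may assume that it starts within $3\delta$ of $z_0$ and ends at a vertex $y$ within $3\delta$ of the other end of $I$.

If $d(p(t_j),z_j)\le3\delta$, two applications of (H) give $(p(t_j)|y)_{z_{j+1}}\le2\delta$. By (B) and induction there are times $t_0\le\dots\le t_k$ with $d(p(t_j),z_j)\le3\delta$. More than half of the indices $j<k$ satisfy $t_{j+1}-t_j\le4K\ell$. For each of them, $p$ meets
$$\Sigma_j=\{g:\ d(g,z_j)\le3\delta\text{ and }d(gu,z_{j+1})\le3\delta\text{ for some }|u|\le4K\ell\}.$$
Any such $u$ has $\|u\|\ge\ell(6\delta)$. Suppose $g,g'\in\Sigma_j$, with corresponding $u,u'$. Then $q=g^{-1}g'$ satisfies $\|q\|\le6\delta$ and $d(qu',u)\le6\delta$. By (A), $q$ lies in a finite set depending only on $K$. So the size and the word diameter of $\Sigma_j$ are bounded in terms of $K$. The union of the $\Sigma_j$ gives (1). Any two paths meet a common $\Sigma_j$, which gives (2).
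\end{proof}

\begin{lemma}\label{backtrack}
Fix $\eta>0$. If $T$ is large, $|u|=|v|=T$ and $|uv|=2T$, then $(u^{-1}|v)<\eta T$.
\end{lemma}
\begin{proof}
Otherwise word geodesics from $1$ to $u^{-1}$ and to $v$ both cross $I(v,\eta T)$. Lemma~\ref{crossing}(2), with $K=2/\eta$, gives vertices $g,g'$ on them with
$$R\ge d_S(g,g')=|g|+|g'|\ge\eta T-6\delta.$$
This is false for large $T$.
\end{proof}

\subsection{Straight paths}

\begin{definition}
Let $0<\theta\le1$ and $b\ge0$. A path $p$ is \emph{$(\theta,b)$-straight at time $t$} if $d(p(s),p(t))\ge\theta|s-t|-b$ for all $s$, and $(p(r)|p(s))_{p(t)}\le b$ whenever $r\le t\le s$.
\end{definition}

\begin{lemma}\label{bottleneck}
For all $\theta,b$ and $A\ge1$ there is $R$ with the following property. Let $p$ be $(\theta,b)$-straight at $t$. Let $q$ be a path with the same endpoints, in which any subpath from $g$ to $h$ has length at most $Ad_S(g,h)+A$. Then $q$ passes within word distance $R$ of $p(t)$.
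\end{lemma}
\begin{proof}
Assume $t=0$ and $p(0)=1$. Let $R_1$ be the constant of Lemma~\ref{crossing} for $K=12A/\theta$. Let $k,k'\ge0$ be least such that $p(k)$ and $p(-k')$ are within word distance $R_1$ of vertices $y$ and $x$ of $q$, respectively. By symmetry assume $k\ge k'$. It suffices to bound $k$, so suppose that $k$ is large in terms of $\theta,b,A$.

The subpath $q'$ of $q$ between $x$ and $y$ has length at most $3Ak$. Let $I=I(p(k),\theta k/2)$, and let $z$ be an end of $I$. Then $(o|p(k))_z=0$, and $(y|p(k))_z$ is large. We have $(x|p(k))\le b+R_1$, so $(x|z)\le b+R_1+\delta$ by (H). Hence $(x|o)_z$ is large too. Applying (H) twice gives $(x|y)_z\le2\delta$.

By (B), both $q'$ and $p|_{[0,k]}$ cross $I$. By Lemma~\ref{crossing}(2), some $p(s)$ with $0\le s\le k$ is within word distance $R_1$ of $q$ and within $3\delta$ of $I$. The second condition excludes $s=k$. This contradicts the choice of $k$.
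\end{proof}

\section{Tame functions}\label{tamesec}

\begin{definition}
A function $\phi:G\to\R$ is \emph{Lipschitz on both sides} if there is $D$ with $|\phi(agb)-\phi(g)|\le D(|a|+|b|)$ for all $a,g,b$. Such a function is \emph{almost additive} if
\begin{equation}\label{defect}
|\phi(uv)-\phi(u)-\phi(v)|
\end{equation}
is bounded over all geodesic words $uv$. It is \emph{tame} if, for each $\theta$ and $b$, the quantity \eqref{defect} is bounded over the geodesic words $uv$ that are $(\theta,b)$-straight at time $|u|$.
\end{definition}

Tame functions form a vector space. The space may depend on $X$, and we are free to choose $X$ to suit $\phi$. Almost additive functions are tame for every $X$.

\begin{example}
A \emph{quasimorphism} is a function for which \eqref{defect} is bounded over all $u,v\in G$. Every quasimorphism is almost additive.
\end{example}

\begin{example}
Let $G$ be hyperbolic. For a bicombable function, \eqref{defect} is bounded when $uv$ belongs to the combing \cite[\S3.3]{CF}. The same holds for the functions of \cite{Cantrell}. Indeed, if $u'$ is a short word leading to the same state as $u$, the H\"older condition gives $\phi(uv)-\phi(u)=\phi(u'v)-\phi(u')+O(1)$, and this is $\phi(v)+O(1)$. Since geodesics with common endpoints fellow travel, all these functions are almost additive.
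\end{example}

\begin{example}\label{wordlength}
Let $S'$ be a finite set generating $G$ as a semigroup. An $S'$-geodesic, rewritten in the letters of $S$, is a path $q$ as in Lemma~\ref{bottleneck}. So if $uv$ is straight at $|u|$, an $S'$-geodesic from $1$ to $uv$ passes near $u$. Hence $|\cdot|_{S'}$ is tame.
\end{example}

\begin{example}\label{displacement}
Suppose $G$ acts on a geodesic hyperbolic space $Y$ with a loxodromic WPD element, and let $y\in Y$. The projection complex built from the translates of its axis is an unbounded quasi-tree $X$ on which $G$ acts acylindrically, and $\|g\|\le Cd_Y(y,gy)+C$; see \cite{BBF,BBFS}, and \cite[\S1.3]{DY2} for this formulation. For this $X$, we claim that $g\mapsto d_Y(y,gy)$ is tame.

Let $p$ be straight at $0$ with $p(0)=1$, and put $y_s=p(s)y$. We must bound the Gromov product $r$ in $Y$, based at $y$, of the ends of this sequence. Straightness gives
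\begin{equation}\label{Yprogress}
d_Y(y_s,y_{s'})\ge c(s'-s)-C\qquad(s\le0\le s').
\end{equation}
In particular $(y_s|y_{s+1})_y\ge c|s|-C$. For small $\epsilon$, the function $e^{-\epsilon(\cdot|\cdot)_y}$ satisfies the triangle inequality along chains up to a constant factor. Summing, we get $(y_k|y_s)_y\ge ck-C$ for $s\ge k\ge0$, and similarly for negative times.

So after truncating $p$ to times in $[-Cr,Cr]$, the Gromov product of its ends is still at least $r-C$. A path of length $O(r)$ in $Y$ passes within $O(\log r)$ of every point of a geodesic joining its ends. Thus, if $r$ is large, both halves of $p$ pass within $O(\log r)$ of a common point at distance $r-O(1)$ from $y$. They do so at times of modulus at least $cr$, so \eqref{Yprogress} bounds $r$.
\end{example}

\section{Growth and combings}\label{growthsec}

\subsection{Purely exponential growth}

Let $\lambda=\lim|G_n|^{1/n}$. Since $G$ contains a nonabelian free group, $\lambda>1$. Since $|G_n|$ is submultiplicative, $|G_n|\ge\lambda^n$. The \emph{weight} of a set $A$ of elements or words is
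$$m(A)=\sum_{g\in A}\lambda^{-|g|}.$$
We call $A$ \emph{thin} if its members of length $n$ have total weight $O(\rho^n)$ for some $\rho<1$.

The next lemma concerns sets that are usually infinite. It is essential that it sums over all word lengths at once.

\begin{lemma}\label{shell}
There is $C$ such that $m\{g:r\le\|g\|<r+1\}\le C$ for all $r\ge0$.
\end{lemma}
\begin{proof}
We may assume that $r$ is large. Indeed, right multiplication by a fixed element of large norm moves the remaining shells into finitely many large ones, and changes weights by a bounded factor.

Take $F$ as in Lemma~\ref{connector}, with $\ell$ to be chosen. Split the shell into $|F|$ parts, such that for each part a single $f\in F$ satisfies $(g^{-1}|f)\le c_0$ and $(f^{-1}|g)\le c_0$ for all its members $g$. Let $h=g_1f\cdots g_kf$ with the $g_j$ in one part. The broken geodesic through $1,g_1,g_1f,g_1fg_2,\dots,h$ has long sides, and Gromov products at most $c_0$ at its corners. Hence its corners lie within a distance of $[o,ho]$ that depends only on $c_0$ and $\delta$.

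Suppose $h=g_1'f\cdots g_k'f$ is a second such expression. Then $\|g_1\|$ and $\|g_1'\|$ differ by at most $1$, while $\|g_1f\|$ and $\|g_1'f\|$ differ by at most $1+2c_0$. So $q=g_1^{-1}g_1'$ moves both $o$ and $fo$ by at most some $\epsilon=\epsilon(c_0,\delta)$. Choose $\ell\ge\ell(\epsilon)$. By (A) there are at most $N(\epsilon)$ such $q$, and they form a symmetric set containing $1$. We can therefore colour $G$ with $N(\epsilon)$ colours so that $g$ and $gq$ have different colours for each such $q\ne1$.

Let $A$ be the set of elements of one colour in one part. By induction, the products $g_1f\cdots g_kf$ with $g_j\in A$ and $k$ fixed are distinct. So for $0<z<1/\lambda$ and all $k$,
$$\Big(\sum_{g\in A}z^{|g|+|f|}\Big)^k\le\sum_{h\in G}z^{|h|}<\infty.$$
The sum in parentheses is thus at most $1$. Letting $z\to1/\lambda$ gives $m(A)\le\lambda^{|f|}$.
\end{proof}

\begin{theorem}\label{pure}
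There is $C$ with $\lambda^n\le|G_n|\le C\lambda^n$ for all $n$.
\end{theorem}
\begin{proof}
Submultiplicativity gives $2\sqrt{m(G_n)}\le m(G_k)+m(G_{n-k})$ for $0\le k\le n$. Sum over $k$, and use $\|g\|\le|g|$ and Lemma~\ref{shell}:
$$(n+1)\sqrt{m(G_n)}\le\sum_{k\le n}m(G_k)\le m\{g:\|g\|\le n\}\le C(n+1).\qedhere$$
\end{proof}

\begin{proposition}[Ding--Yang \cite{DY2}]\label{gap}
There is $\theta\in(0,1/2)$ such that the set $\{g:\|g\|\le2\theta|g|\}$ is thin.
\end{proposition}
\begin{proof}
We first show that for fixed $\eta>0$,
\begin{equation}\label{smallshadow}
\sup_{x\in X}\ m\{v\in G_k:(x|v)\ge\eta k\}\to0\qquad(k\to\infty).
\end{equation}
By \eqref{shadow} and Lemma~\ref{crossing}(1), a geodesic word for such a $v$ has a prefix in a set of $O(k)$ elements. This set depends only on $x$ and $k$, and its members have length at least $\eta k/2-3\delta$. By Theorem~\ref{pure}, the weight in question is $O(k\lambda^{-\eta k/2})$.

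Let $C_0$ bound both $m(G_n)$ and the weights in Lemma~\ref{shell}, and let $\epsilon$ be small. Average over $k\in(k_0,2k_0]$ and use Lemma~\ref{shell}. This gives arbitrarily large $k$ with $m\{v\in G_k:\|v\|\le\epsilon k\}\le3C_0\epsilon$. Put $\beta=1/(\epsilon^2k)$. For $g\in G$ we have $\|gv\|-\|g\|=\|v\|-2(g^{-1}|v)\ge-k$. Consider first the $v$ with $(g^{-1}|v)\ge\epsilon^2k$, and divide the others according to whether $\|v\|\le\epsilon k$. By \eqref{smallshadow}, uniformly in $g$,
$$\sum_{v\in G_k}\lambda^{-k}e^{-\beta(\|gv\|-\|g\|)}\le o(1)e^{1/\epsilon^2}+3C_0\epsilon e^2+C_0e^{2-1/\epsilon}.$$
Choose $\epsilon$, and then $k$, so that this is at most $1/2$. Cutting geodesic words into blocks of length $k$ gives $\sum_{g\in G_n}\lambda^{-n}e^{-\beta\|g\|}\le C2^{-n/k}$. Any $\theta$ with $2\beta\theta<(\log2)/k$ will now do.
\end{proof}

\subsection{Cuts}

Order $S$, and order words by length and then lexicographically; write $\prec$ for this order. The \emph{normal form} of an element is the least word representing it. The language $L$ of normal forms is closed under taking subwords, and we identify it with $G$. Fix $\theta$ as in Proposition~\ref{gap}, and fix an integer $T$ large enough for the next two lemmas.

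\begin{definition}
A \emph{cut} of a word $w$ is a multiple $t$ of $T$, with $T\le t\le|w|-T$, such that
$$d(w_s,w_t)\ge\theta(|s-t|+T)\qquad\text{whenever }0\le s\le|w|\text{ and }|s-t|\ge T.$$
\end{definition}

\begin{lemma}\label{local}
Let $t$ be a cut of $w$, and suppose that $w[t-T,t+T]$ is geodesic.
\begin{enumerate}
\item The path $w$ is $(\theta,T)$-straight at $t$.
\item The cuts of $w$ before $t$ are those of $w[0,t+T]$. The cuts of $w$ after $t$ are those of $w[t-T,|w|]$, shifted by $t-T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r\le t-T$ and $s\ge t+T$. The path $w[t+T,s]$ stays at distance at least $2\theta T$ from $w_t$. So (B) gives $(w_{t+T}|w_s)_{w_t}\ge2\theta T-\delta$, and likewise $(w_{t-T}|w_r)_{w_t}\ge2\theta T-\delta$. By Lemma~\ref{backtrack}, $(w_{t-T}|w_{t+T})_{w_t}\le\theta T/4$. Applying (H) twice gives $(w_r|w_s)_{w_t}\le\theta T/4+2\delta\le\theta T/2$. This implies (1), because the conditions involving a time within $T$ of $t$ are trivial. It also gives
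$$d(w_r,w_s)\ge\theta(t-r+T)+\theta(s-t+T)-\theta T=\theta(s-r+T).$$
So the inequality in the definition of a cut is automatic for such pairs $r,s$. This proves (2).
\end{proof}

\begin{lemma}\label{fewcuts}
The words of $L$ with at most two cuts form a thin set.
\end{lemma}
\begin{proof}
Let $w$ be such a word, of length $n$. Call $[s,t]$ \emph{slow} if $t-s\ge T$ and $\|w[s,t]\|\le2\theta(t-s)$. Every multiple of $T$ in $[T,n-T]$ that is not a cut is an end of a slow interval. Hence the slow intervals cover a set of length at least $(n-4T)/2$. A minimal subcover splits into two families of disjoint intervals, and one of them has total length at least $(n-4T)/4$.

This family has at most $n/T$ members. By Theorem~\ref{pure} and Proposition~\ref{gap}, the words for which a given such family is slow have weight at most $C^{2n/T+1}\rho^{(n-4T)/4}$, with $C$ and $\rho$ independent of $T$. There are at most $\sum_{i\le2n/T}\binom{n+1}{i}$ families. For large $T$ the product of these bounds decays exponentially in $n$.
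\end{proof}

\subsection{A digraph with finitely many vertices}

Call $u\in L$ \emph{marked} if $|u|-T$ is a cut of $u$. The \emph{state} of a marked word $u$ is the pair $(x(u),\F(u))$, where $x(u)$ is its suffix of length $2T$ and
$$\F(u)=\{v:\ uv\in L\text{ and }|u|-T\text{ is a cut of }uv\}.$$

\begin{lemma}
There are only finitely many states.
\end{lemma}
\begin{proof}
Let $R-T$ be the constant of Lemma~\ref{bottleneck} for $(\theta,T)$ and $A=1$. Attach the following data to a marked word $u$: the word $x(u)$, and, for each $b\in G$ with $|b|\le2R$, the number $|ub|-|u|$ and whether the normal form of $ub$ precedes $u$. There are finitely many possibilities. Let $u,u'$ have the same data, and let $v\in\F(u')$. We show that $v\in\F(u)$.

The time $|u|-T$ is a cut of the word $uv$. Indeed, the conditions to its left involve only $u$, and those to its right are the same as in $u'v$. By Lemmas~\ref{local} and~\ref{bottleneck}, the normal form $y$ of $uv$ passes through $ub$ for some $|b|\le R$. Therefore
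$$|y|=|ub|+|b^{-1}v|=|u|-|u'|+|u'b|+|b^{-1}v|\ge|u|-|u'|+|u'v|=|u|+|v|,$$
so $uv$ is geodesic.

Write $y=y'z$ with $|y'|=|u|$. Then $y'$ is the normal form of $ub'$ for some $|b'|\le2R$. If $y'\prec u$, then the normal form $y''$ of $u'b'$ has length $|u'|$ and precedes $u'$. So $y''z$ precedes $u'v$ and represents the same element, which is impossible. Since $y\preceq uv$, we conclude that $y'=u$. Then $z=v$, as both are normal forms.
\end{proof}

We define a digraph $\Gamma$ whose vertices are the states. The edges leaving $(x,\F)$ are the nonempty words $a\in\F$ such that the cuts of $xa$ are exactly $T$ and $T+|a|$. If $u$ has state $(x,\F)$, then Lemma~\ref{local}(2) shows that $ua$ is marked and that
$$\F(ua)=\{v:\ av\in\F\text{ and }T+|a|\text{ is a cut of }xav\}.$$
So the state of $ua$ depends only on $(x,\F)$ and $a$. It is the endpoint of the edge $a$.

An \emph{initial word} is a marked word with only one cut. A \emph{terminal word} at $(x,\F)$ is a word $v\in\F$ such that $T$ is the only cut of $xv$. The empty word is always terminal.

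Suppose $w\in L$ has cuts $t_0<\dots<t_k$, and divide it at the times $t_j+T$. By Lemma~\ref{local}(2), the result is an initial word $u$, a path $a_1,\dots,a_k$ in $\Gamma$ starting at the state of $u$, and a terminal word at the end of this path. Conversely, by induction on $k$ and the same lemma, every such sequence spells a word of $L$ whose cuts are exactly the expected ones. So these sequences correspond bijectively to the words of $L$ that have a cut. By Lemma~\ref{fewcuts}, the initial words, the edges and the terminal words form thin sets.

\subsection{Components}

For a set of words $A$, let $A^*$ be the set of their finite concatenations. When factorization in $A^*$ is unique, the \emph{renewal times} of $a_1\cdots a_k$ are the numbers $|a_1\cdots a_j|$, for $0\le j\le k$.

\begin{theorem}\label{structure}
There are a thin set $L_0\subset L$ and finitely many triples $(U_i,A_i,V_i)$ of nonempty thin sets of words with the following properties.
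\begin{enumerate}
\item $L\setminus L_0$ is the disjoint union of the sets $U_iA_i^*V_i$. Each of its words has a unique factorization $ua_1\cdots a_kv$ with $u\in U_i$, $a_j\in A_i$ and $v\in V_i$.
\item $m(A_i)=1$.
\item Every word of $M_i:=A_i^*$ is $(\theta,3T)$-straight at each of its renewal times.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $P(z)$ be the matrix, indexed by pairs of states, whose entries are the sums of $z^{|a|}$ over the edges $a$ from one state to the other. It is finite for some $z>1/\lambda$. Distinct paths from a given state spell distinct words of $L$, so $\sum_kP(z)^k$ converges for $0<z<1/\lambda$. Hence $P(1/\lambda)$ has spectral radius at most $1$.

Call a strongly connected component of $\Gamma$ \emph{maximal} if its block of $P(1/\lambda)$ has spectral radius $1$. Choose a base vertex $s_i$ in each maximal component. Deleting the base vertices leaves a matrix of spectral radius less than $1$ at $z=1/\lambda$, and hence for slightly larger $z$. So the paths that avoid base vertices, except perhaps at their ends, form a thin set.

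Let $A_i$ be the set of first return loops at $s_i$. It is thin. Conjugation by the Perron eigenvector turns the block of the component into the matrix of a finite irreducible Markov chain. This chain is recurrent, so $m(A_i)=1$. By the renewal theorem (see \eqref{renewal} below), the words of $A_i^*$ of length $n$ have weight bounded below when $n$ is a large multiple of a fixed integer.

It follows that no path leads from $s_i$ to $s_j$ for $i\ne j$. Otherwise, placing loops at $s_i$ before such a path and loops at $s_j$ after it would make $m(G_n)$ unbounded, contrary to Theorem~\ref{pure}.

Let $L_0$ consist of the words that have no cut or whose path meets no base vertex. Divide every other word at its first and last visits to its base vertex $s_i$. This defines $U_i$ and $V_i$, and proves (1). For (3), precede $w\in M_i$ by a marked word with state $s_i$. Each renewal time of $w$ then comes $T$ steps after a cut, and Lemma~\ref{local}(1) applies.
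\end{proof}

Suppose $A$ is thin, $m(A)=1$, and factorization in $A^*$ is unique. Let $d_0$ be the greatest common divisor of the lengths in $A$, and let $u_n$ be the weight of the words of length $n$ in $A^*$. The series $\sum u_nz^n=(1-\sum_{a\in A}(z/\lambda)^{|a|})^{-1}$ is meromorphic on a disc of radius greater than $1$. Its only poles in the closed unit disc are simple, and lie at the $d_0$-th roots of unity. Thus, for some $u_\infty>0$,
\begin{equation}\label{renewal}
u_n=u_\infty+O(\rho^n)\quad\text{if }d_0\mid n,\qquad u_n=0\quad\text{otherwise}.
\end{equation}
Summing over the sets $U_i$ and $V_i$ gives the following.

\begin{corollary}\label{asymptotic}
There are a periodic sequence $c_n\ge1$ and a number $\rho<1$ such that $|G_n|=(c_n+O(\rho^n))\lambda^n$.
\end{corollary}

\begin{remark}
Ding and Yang \cite{DY2} show that the ball $B_n$ meets $\asymp|B_n|/n$ conjugacy classes. They deduce that the conjugacy growth series is transcendental whenever growth is purely exponential. By Theorem~\ref{pure}, that hypothesis always holds.
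\end{remark}

\section{Probability on a free monoid}\label{probsec}

In this section $A$ is any thin set of nonempty words such that $m(A)=1$ and factorization in $M=A^*$ is unique. The function $\phi$ is defined on words, and satisfies
\begin{align}
|\phi(xwy)-\phi(w)|&\le D(|x|+|y|)&&\text{for all words }x,w,y,\label{lip}\\
|\phi(xy)-\phi(x)-\phi(y)|&\le D&&\text{for }x,y\in M.\label{add}
\end{align}
Let $a_1,a_2,\dots$ be independent elements of $A$ with law $m$, and let $\omega=a_1a_2\cdots$. Put $Y_n=\phi(\omega_n)$. For large $n$ divisible by $d_0$, let $Z_n$ be the value of $\phi$ at a uniformly random word of length $n$ in $M$. This word is distributed as $\omega_n$, conditioned on the event that $n$ is a renewal time. That event has probability $u_n\ge c$.

A family of random variables $\Delta$ is \emph{negligible} if $\Prob(|\Delta|>r)\le C\rho^r$ uniformly. For example, the length of the factor of $\omega$ containing a given letter is negligible.

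\subsection{Cumulants}

\begin{lemma}\label{coupling}
There are couplings, with $\Delta$ negligible, in which
\begin{enumerate}
\item $Y_{n+k}=Y_n+Y_k'+\Delta$, where $Y_k'$ is a copy of $Y_k$ independent of $Y_n$;
\item $Z_n=Y_n+\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $n'$ be the first renewal time at or after $n$, and write $\omega=\omega_{n'}\omega'$. Let $k'$ be the first renewal time of $\omega'$ at or after $k$. Put $Y'_k=\phi(\omega_k')$. By \eqref{lip} and \eqref{add}, $|\Delta|\le D+2D(n'-n+k'-k)$.

For (2), let $\tau$ be the first renewal time at or after $n-r$. Conditioning on a renewal at $n$ multiplies the law of $\omega_\tau$ by $u_{n-\tau}/u_n$. This factor is bounded, and by \eqref{renewal} it is $1+O(\rho^{r/2})$ unless $\tau>n-r/2$. So the conditioned and unconditioned laws of $\omega_{n-r}$ differ in total variation by an amount that is exponentially small in $r$.

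Couple the two words of length $n$ greedily. Match as much mass as possible on whole words, then match the remaining mass on prefixes of length $n-1$, and so on. For every $r$, the prefixes of length $n-r$ then differ with probability equal to that total variation distance. Now use \eqref{lip}.
\end{proof}

By Lemma~\ref{coupling}(1), the sequence $\E Y_n$ is additive up to a bounded error. So $\E Y_n=nE+O(1)$ for some $E$. \emph{For the rest of this section we replace $\phi$ by $\phi-E|\cdot|-\phi(\varnothing)$}, so that $\E Y_n=O(1)$ and $\phi(\varnothing)=0$.

\begin{lemma}\label{cumulants}
We have $\E e^{c|Y_n|/\sqrt n}\le2$. There is $\sigma\ge0$ such that $\operatorname{Var}Y_n=n\sigma^2+O(\sqrt n)$ and
\begin{equation}\label{expansion}
\log\E e^{zY_n}=\tfrac12n\sigma^2z^2+\kappa_nz^3+O(|z|)\qquad(z\in\mathbb C,\ |z|\le c/\sqrt n).
\end{equation}
Here $6\kappa_n$ is the third cumulant of $Y_n$, and
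\begin{equation}\label{slow}
|\kappa_n/n-\kappa_k/k|\le C(1+|\log(n/k)|).
\end{equation}
In particular $\kappa_n=O(n\log 2n)$, and $Y_n/\sqrt n$ converges in law to a centred normal variable of variance $\sigma^2$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{coupling}(1) to split $n$ into $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. Repeat independently in each half, until all pieces have length $1$. This writes $Y_n-\E Y_n$ as a sum over levels $j\le\log_2n+1$. Level $j$ contributes a sum of at most $2^j$ independent, centred, negligible variables. By Bernstein's inequality this sum has exponential Orlicz norm $O(2^{j/2})$. Adding the norms proves the first claim.

After decreasing $c$, we have $|\E e^{zY_n}-1|\le1/2$ for $|z|\le c/\sqrt n$. So $f_n(z)=\log\E e^{zY_n}$ is analytic on this disc. Lemma~\ref{coupling}(1) and the Cauchy--Schwarz inequality give
$$|f_{n+k}(z)-f_n(z)-f_k(z)|\le C|z|\qquad(|z|\le c/\sqrt{n+k}).$$
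Write $f_n(z)=e_nz+\frac12v_nz^2+\kappa_nz^3+z^4g_n(z)$. By Cauchy's estimates and the maximum principle, the sequences $v$, $\kappa$ and $g$ are additive up to errors $O((n+k)^{1/2})$, $O(n+k)$ and $O((n+k)^{3/2})$, respectively. The last bound is uniform on the disc.

It follows that $2^{-j}v_{2^jn}$ converges, as $j\to\infty$, to a limit within $O(\sqrt n)$ of $v_n$. This limit is additive in $n$, so it has the form $n\sigma^2$. Repeated halving bounds $|g_n|$ by $C\sum_j2^j(n/2^j)^{3/2}=O(n^{3/2})$ on $|z|\le c/\sqrt n$. Together with $e_n=O(1)$, these estimates give \eqref{expansion}.

Finally, $2^{-j}\kappa_{2^j}$ changes by $O(1)$ when $j$ increases by $1$. Let $2^J\le n<2^{J+1}$, and add up the binary digits of $n$ starting with the smallest. This gives $\kappa_n=n2^{-J}\kappa_{2^J}+O(n)$, and \eqref{slow} follows.
\end{proof}

\begin{lemma}\label{degenerate}
If $\sigma=0$, then $\phi$ is bounded on $M$.
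\end{lemma}
\begin{proof}
By Lemma~\ref{coupling}(1), the standard deviation $s_n$ of $Y_n$ satisfies $s_{2n}-C\ge\sqrt2(s_n-C)$ for a suitable $C$. If some $s_n$ exceeded $C$, then $\sigma$ would be positive. So $\E|Y_n|$ is bounded.

Suppose $x\in M$ has $|\phi(x)|>2r+D$. Almost surely $x$ occurs in $\omega$ between two renewal times. So the first renewal time $\tau$ with $|\phi(\omega_\tau)|>r$ is finite. Choose $n$ with $\Prob(\tau\le n)\ge1/2$. Given $\omega_\tau$ with $\tau\le n$, we have $Y_n=\phi(\omega_\tau)+Y'_{n-\tau}+\Delta$, with $Y'$ a new copy of $Y$ and $\Delta$ negligible. Thus $\E|Y_n|\ge(r-C)/2$, which bounds $r$.
\end{proof}

\subsection{Removing the logarithm}

From now on in this section, assume $\sigma>0$.

\begin{proposition}\label{third}
We have $\kappa_n=O(n)$.
\end{proposition}
\begin{proof}
Fix a large $n$. Let $N$ be independent of $\omega$, with $\Prob(N\ge j)=e^{-j/n}$ for integers $j\ge0$. Let $w=a_1\cdots a_K$ consist of the factors of $\omega$ completed by time $N$. The probability that $w=x$ is proportional to $\lambda^{-|x|}e^{-|x|/n}$, so it is unchanged by reversing the order of the factors. Also, given $a_1,\dots,a_k$ and the event $K\ge k$, the word $a_{k+1}\cdots a_K$ has the law of $w$.

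Put $W=\phi(w)$, and let $\alpha_j$ and $\alpha_j'$ be the $j$-th moments of $W^+$ and $W^-$. The difference $W-Y_N$ is negligible. So Lemma~\ref{cumulants} gives
\begin{equation}\label{moments}
\alpha_1-\alpha_1'=O(1),\qquad \alpha_1\ge c\sqrt n,\qquad \E|W|^j=O(n^{j/2})\quad(j\le3).
\end{equation}
With \eqref{slow}, it also gives $\E W^3=6\,\E\kappa_N+O(n)=6\kappa_n+O(n)$. It remains to prove that $\alpha_3-\alpha_3'=O(n)$.

Put $X_k=\phi(a_1\cdots a_k)$ and
$$H=\max_{0\le k\le K}X_k,\qquad H'=\max_{0\le k\le K}\big(-\phi(a_{k+1}\cdots a_K)\big).$$
By \eqref{add}, $|W-H+H'|\le D$. So the means $\mu=\E H$ and $\mu'=\E H'$, which are finite, satisfy
\begin{equation}\label{WH}
\mu-\mu'=O(1).
\end{equation}

For $x>0$, let $\tau_x$ be the first $k$ with $X_k\ge x$, and let $\xi_x=X_{\tau_x}-x$. We claim that
\begin{equation}\label{overshoot}
\int_0^\infty\E\big[(1+\xi_x)^2;\ \tau_x\le K\big]\,dx\le C(1+\mu).
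\end{equation}
Let $r\ge1$ be an integer, and call $k<\tau_x$ an \emph{$r$-visit} if $X_k\ge x-r$. By the central limit theorem of Lemma~\ref{cumulants}, after any $r$-visit the level $x$ is reached within $Cr^2$ more factors with probability at least $1/4$. Starting at the first $r$-visit, we see that the expected number of $r$-visits $k\le K$ is at most $Cr^2\,\Prob(H\ge x-r)$.

Now suppose $\tau_x=k+1\le K$, and let $r$ be least such that $k$ is an $r$-visit. By \eqref{lip}, $D|a_{k+1}|\ge r-1+\xi_x$. The factor $a_{k+1}$ is independent of $N,a_1,\dots,a_k$, and its length has an exponential tail. So the integrand in \eqref{overshoot} is at most $C\sum_rr^2\rho^r\,\Prob(H\ge x-r)$. Integrating in $x$ proves the claim.

If $W>x$, then $\tau_x\le K$. On the event $\tau_x\le K$ we have $W-x=W'+O(1+\xi_x)$, where $W'$ is a copy of $W$ independent of the history up to $\tau_x$. Also $\int_0^\infty\Prob(\tau_x\le K)\,dx=\mu$. Hence, for $j=1,2$, \eqref{moments} and \eqref{overshoot} give
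$$\alpha_{j+1}=(j+1)\int_0^\infty\E\big((W-x)^+\big)^j\,dx=(j+1)\mu\alpha_j+O\big((1+\mu)n^{(j-1)/2}\big).$$
The case $j=1$ and \eqref{moments} show that $\mu=O(\sqrt n)$. The two cases together then give
$$\alpha_3=6\mu^2\alpha_1+O(n).$$

Finally, reverse all words and replace $\phi$ by $-\phi$. The new system satisfies \eqref{lip} and \eqref{add}, and its variables $Z_k$ are the negatives of the old ones. By Lemma~\ref{coupling}(2) it has $E=0$ and the same $\sigma$. Its variables $W$ and $H$ are distributed as the old $-W$ and $H'$. Therefore $\mu'=O(\sqrt n)$ and $\alpha_3'=6\mu'^2\alpha_1'+O(n)$. By \eqref{moments} and \eqref{WH}, $\alpha_3-\alpha_3'=O(n)$.
\end{proof}

\subsection{The rate of convergence}

Write $\widehat Z(t)=\E e^{itZ}$ and $\gamma_n(t)=e^{-n\sigma^2t^2/2}$.

\begin{lemma}\label{charfn}
For all real $t$ we have $|\widehat Z_n(t)-\gamma_n(t)|\le C|t|$, with $C$ independent of $n$.
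\end{lemma}
\begin{proof}
By Lemma~\ref{coupling}(2), it suffices to bound $\epsilon_n=|\widehat Y_n(t)-\gamma_n(t)|$. With $c$ as in \eqref{expansion}, we may assume $0<|t|\le c$. Let $k=\lfloor c^2/t^2\rfloor$. For $n\le k$ the bound follows from \eqref{expansion} and Proposition~\ref{third}, since $n|t|^3\le c^2|t|$. For all $n$, Lemma~\ref{coupling}(1) gives
$$\epsilon_{n+k}\le\gamma_k(t)\epsilon_n+\epsilon_k+C|t|.$$
Since $\gamma_k(t)\le e^{-c^2\sigma^2/4}<1$, the lemma follows by iteration.
\end{proof}

This bound is too weak to insert directly into the smoothing inequality. We apply it instead to three independent pieces. Let $Q(Z,h)=\sup_x\Prob(x\le Z\le x+h)$. We use the following inequalities of Esseen \cite[Chapters III and V]{Petrov}, valid with an absolute constant for all $h,s>0$:
\begin{gather}
Q(Z,h)\le Ch\int_{-1/h}^{1/h}|\widehat Z|\,dt,\qquad h\int_{-1/h}^{1/h}|\widehat Z|^2\,dt\le CQ(Z,h),\label{conc}\\
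\sup_x|\Prob(Z\le x)-\Phi(x/s)|\le C\int_{-1/h}^{1/h}\big|\widehat Z(t)-e^{-s^2t^2/2}\big|\frac{dt}{|t|}+\frac{Ch}{s}.\label{smooth}
\end{gather}

\begin{theorem}\label{BE}
We have $\sup_x|\Prob(Z_n\le x\sigma\sqrt n)-\Phi(x)|=O(n^{-1/2})$.
\end{theorem}
\begin{proof}
Take a uniformly random word of length $n$ in $M$. Condition on the factors containing the letters in positions $\lfloor n/3\rfloor$ and $\lfloor2n/3\rfloor$, and on their locations. The sum $r$ of their lengths is negligible, so we may discard the event $r>n/20$ at a cost $O(\rho^n)$. The three remaining pieces are independent uniform words in $M$, of lengths $n_j\in[n/4,n/2]$. Thus, conditionally,
$$Z_n=\Sigma+O(r),\qquad \Sigma=Z_{n_1}+Z_{n_2}+Z_{n_3},$$
with independent summands and a deterministic bound on the error.

We first bound $q_n=Q(Z_n,h)$, for a constant $h\ge1$ to be chosen. Apply Lemma~\ref{charfn} to $Z_{n_1}$, and use both parts of \eqref{conc}:
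$$Q(\Sigma,h)\le Ch\int_{-1/h}^{1/h}\Big(\gamma_{n_1}+\frac Ch\Big)|\widehat Z_{n_2}\widehat Z_{n_3}|\,dt\le\frac{Ch}{\sqrt n}+\frac Ch\max(q_{n_2},q_{n_3}).$$
The error $O(r)$ multiplies this bound by at most $Cr$, and $\E r$ is bounded. Hence, with $C_1\ge1$ independent of $h$,
$$q_n\le\frac{C_1h}{\sqrt n}+\frac{C_1}h\max_{n/4\le k\le n/2}q_k.$$
Take $h=4C_1$. Induction gives $q_n=O(n^{-1/2})$. By \eqref{conc}, it follows that $\int_{-1/h}^{1/h}|\widehat Z_n|^2\,dt=O(n^{-1/2})$.

Now replace the three factors of $\widehat\Sigma$ by Gaussian ones, one at a time. Lemma~\ref{charfn} gives
$$|\widehat\Sigma(t)-\gamma_{n-r}(t)|\le C|t|\sum_{j=1}^3\big(|\widehat Z_{n_j}(t)|^2+\gamma_{n_j}(t)^2\big).$$
By \eqref{smooth}, the distribution function of $\Sigma$ is within $O(n^{-1/2})$ of $\Phi(x/(\sigma\sqrt{n-r}))$. Adding the error $O(r)$ and replacing $n-r$ by $n$ costs $O(rn^{-1/2})$. Averaging over the conditioning completes the proof.
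\end{proof}

\section{The central limit theorem for tame functions}\label{mainsec}

Let $\phi:G\to\R$ be tame. By Theorem~\ref{structure}(3), the results of \S\ref{probsec} apply to each monoid $M_i$. They give constants $E_i$ and $\sigma_i$, which we must compare. In this section $Y^i_k$ denotes the uncentred variable $\phi(\omega_k)$ for $M_i$.

\subsection{Gluing words}

\begin{lemma}\label{glue}
There is a constant $R$, and for each finite $B\subset G$ a constant $C_B$, with the following property. Let $x\in M_i$ and $y\in M_j$ have length $n$, and let $g\in B$ satisfy $(x^{-1}|gy)\le c_0+\delta$. Let $h$ be the normal form of $xgy$. Then
\begin{enumerate}
\item $\big||h|-2n\big|\le C_B$, and $h$ passes within word distance $C_B$ of the element $x$;
\item $d_S(h_t,x_t)\le R$ for each renewal time $t\le n-C_B$ of $x$;
\item $d_S(h_{|h|-n+t},xgy_t)\le R$ for each renewal time $t\ge C_B$ of $y$.
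\end{enumerate}
\end{lemma}
\begin{proof}
Let $p$ be the path spelled by $x$, the normal form of $g$, and $y$, and let $e$ be its length. By Theorem~\ref{structure}(3), $d(p(s),p(n))\ge\theta|s-n|-b$ for all $s$, with $b$ depending on $B$. Let $r\le n\le s$. By (B),
$$(p(0)|p(r))_{p(n)}\ge\theta(n-r)-b-\delta,\qquad (p(s)|p(e))_{p(n)}\ge\theta(s-n)-b-\delta.$$
By hypothesis $(p(0)|p(e))_{p(n)}\le c_0+\delta$. So by (H), either $(p(r)|p(s))_{p(n)}\le c_0+3\delta$, or one of $n-r$ and $s-n$ is bounded in terms of $B$. After increasing $b$, the path $p$ is therefore $(\theta,b)$-straight at $n$. Lemma~\ref{bottleneck} gives (1).

Let $t$ be a renewal time of $x$, with $n-t$ large in terms of $b$. For $s\ge n$ we have
$$d(p(t),p(s))\ge\theta(s-t)-4b\ge\theta(s-t)/2.$$
By (B), $(p(n)|p(s))_{p(t)}>3T+\delta$. For $r\le t$ we have $(p(r)|p(n))_{p(t)}\le3T$, so (H) gives $(p(r)|p(s))_{p(t)}\le3T+\delta$. Thus $p$ is $(\theta/2,3T+\delta)$-straight at $t$, and these constants do not depend on $B$. By Lemma~\ref{bottleneck}, $h$ passes uniformly close to $x_t$. Since $h$ and $x$ are both geodesics from $1$, this gives (2). The proof of (3) is the same, measuring time from the other end.
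\end{proof}

\subsection{Typical words}

Fix an integer $k\ge1$ and a number $\xi\in\R$. For a word $w$ in $M_l$ or in $U_lM_lV_l$, let $r_w(s)$ be the distance from $s$ to the nearest renewal time of its part in $M_l$. Put
$$\chi_w(s)=|\phi(w[s,s+k])-\xi|.$$
By the ergodic theorem for renewal processes, the averages of $r_\omega(s)$ and $\chi_\omega(s)$ over $s<n$ converge almost surely to finite constants $r_l$ and $\chi_l$. Moving the window $[s,s+k]$ so that it starts at the next renewal time changes $\phi$ by a negligible amount. Hence
\begin{equation}\label{chi}
\chi_l=\E|Y^l_k-\xi|+O(1),\quad\text{uniformly in $k$ and $\xi$.}
\end{equation}

Call $w$ \emph{typical} if the averages of $r_w$ and $\chi_w$ over each half of $w$ are within $1$ of $r_l$ and $\chi_l$. A uniform word of length $n$ in $M_l$ is typical with probability tending to $1$, because it is $\omega_n$ conditioned on an event of probability at least $c$. By Theorem~\ref{structure}, the same holds for a uniform element of $G_n$.

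Fix $i$, $j$ and $B$. Suppose that for each pair $x\in M_i$, $y\in M_j$ we have chosen $g\in B$ as in Lemma~\ref{glue}. By Lemma~\ref{connector}, this is possible when $B=Fg_0$ for any $g_0\in G$. Let $n$ be large and divisible by the periods $d_0$ of both monoids. There are at least $c\lambda^{2n}$ pairs $(x,y)$ of length $n$. By Lemma~\ref{glue}(1), the number of pairs with a given $h$ is bounded in terms of $B$. The number of atypical $h$ of the relevant lengths is $o(\lambda^{2n})$. Consequently,
\begin{equation}\label{triple}
\text{for all large such $n$, there is a pair for which $x$, $y$ and $h$ are typical.}
\end{equation}

\begin{lemma}\label{agree}
The $E_i$ have a common value $E$, and the $\sigma_i$ have a common value $\sigma$.
\end{lemma}
\begin{proof}
Take $B=F$ and $x,y,h$ as in \eqref{triple}, with $h\in U_lM_lV_l$. Gaps between renewal times of a typical word are $O(\sqrt n)$. So Lemma~\ref{glue}(2) gives $d_S(h_s,x_s)\le R+2r_x(s)$ for all but $o(n)$ values of $s\le n$. Since $\phi$ is Lipschitz on both sides,
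$$|\chi_h(s)-\chi_x(s)|\le D\big(d_S(h_s,x_s)+d_S(h_{s+k},x_{s+k})\big).$$
For fixed $k$ and $\xi$ the functions $\chi$ are bounded. Averaging over $s$, with $n$ large, gives $|\chi_l-\chi_i|\le C$, where $C$ is independent of $k$ and $\xi$. The second half of $h$ gives $|\chi_l-\chi_j|\le C$ in the same way. By \eqref{chi},
$$\E|Y^i_k-\xi|=\E|Y_k^j-\xi|+O(1).$$
Put $\xi=kE_i$ and let $k\to\infty$. By Lemma~\ref{cumulants}, the left side is $\sigma_i\sqrt{2k/\pi}+o(\sqrt k)$. This forces $E_j=E_i$, and then $\sigma_j=\sigma_i$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}[Central limit theorem for tame functions]\label{main}
Let $G$ be an acylindrically hyperbolic group with a finite symmetric generating set, and let $\phi:G\to\R$ be tame. Let $\overline\phi_n$ be the value of $\phi$ at a uniformly random element of $G_n$. There are constants $E$ and $\sigma\ge0$ such that
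$$\E\overline\phi_n=nE+O(1),\qquad\operatorname{Var}\overline\phi_n=n\sigma^2+O(\sqrt n).$$
If $\sigma=0$, the variance is bounded. If $\sigma>0$, then
$$\sup_{x\in\R}\left|\frac{|\{g\in G_n:\ \phi(g)\le nE+x\sigma\sqrt n\}|}{|G_n|}-\Phi(x)\right|=O\left(\frac1{\sqrt n}\right).$$
Moreover:
\begin{enumerate}
\item if $\phi$ is a quasimorphism, then $E=0$, and $\sigma>0$ if and only if $\phi$ is unbounded;
\item if $G$ is hyperbolic and $\phi$ is almost additive, then $\sigma>0$ if and only if $\phi-E|\cdot|$ is unbounded.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $E$ and $\sigma$ be as in Lemma~\ref{agree}, and put $\psi=\phi-E|\cdot|$. A uniform element of $G_n$ lies in $L_0$ with probability $O(\rho^n)$. Otherwise it has the form $uwv$ with $u\in U_i$, $w\in M_i$ and $v\in V_i$. A given triple $(i,u,v)$ has probability at most $\lambda^{-r}$, where $r=|u|+|v|$. So $r$ is negligible. Given the triple, $w$ is uniform among the words of length $n-r$ in $M_i$, and $\psi(uwv)=\psi(w)+O(r)$.

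The statements about the mean and variance now follow from Lemmas~\ref{coupling}(2), \ref{cumulants} and~\ref{degenerate}. If $\sigma>0$ and $r\le n/2$, Theorem~\ref{BE} gives the normal approximation conditionally on the triple, with error $O((1+r)n^{-1/2})$. Averaging proves the displayed estimate.

If $\phi$ is a quasimorphism, then $\phi(g)+\phi(g^{-1})$ is bounded. Since $G_n$ is closed under inversion, $E=0$. In both (1) and (2), it is clear that $\sigma=0$ if $\psi$ is bounded.

Conversely, suppose $\sigma=0$. By Lemma~\ref{degenerate}, $\psi$ is bounded on every $M_l$. Fix $g_0\in G$; the constants below do not depend on $g_0$. In case (1), take $B=Fg_0$. In case (2), take $B=Fg_0F$, and apply Lemma~\ref{connector} twice, first on the right of $g_0$ and then on the left. This lets us choose $g\in B$, for each $x$ and $y$, so that in addition
\begin{equation}\label{aligned}
|xgy|\ge|x|+|g_0|+|y|-C.
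\end{equation}

Take $x,y,h$ as in \eqref{triple}, with $n$ large and $h\in U_lM_lV_l$. By typicality, some $s\le n/2$ has $r_x(s)+r_h(s)\le C$. There is a similar time in the second half of $y$. By Lemma~\ref{glue}(2) and (3), there are then a suffix $x'\in M_i$ of $x$, a prefix $y'\in M_j$ of $y$, and a subword $h'\in M_l$ of $h$ such that, in $G$,
$$h'=b\,x'gy'\,b'\qquad\text{with }|b|,|b'|\le C.$$
Hence $\psi(x'gy')$, $\psi(x')$ and $\psi(y')$ are bounded. It remains to see that
$$\psi(x'gy')=\psi(x')+\psi(g_0)+\psi(y')+O(1).$$
In case (1) this holds because $\psi$ is a quasimorphism. In case (2), the triangle inequality shows that \eqref{aligned} also holds for $x'$ and $y'$. By hyperbolicity, a geodesic for $x'gy'$ passes near $x'$ and $x'g$, and the formula follows from almost additivity. In both cases $\psi(g_0)$ is bounded independently of $g_0$.
\end{proof}

Example~\ref{wordlength} gives the following extension of \cite[Corollary~4.27]{CF}.

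\begin{corollary}
Let $S$ and $S'$ be finite symmetric generating sets of an acylindrically hyperbolic group. There are $E>0$ and $\sigma\ge0$ such that, for $g$ uniform in the $S$-sphere of radius $n$, the variable $(|g|_{S'}-nE)/\sqrt n$ converges in law to a centred normal variable of variance $\sigma^2$. If $\sigma>0$, the rate of convergence is $O(n^{-1/2})$.
\end{corollary}

Pseudo-Anosov elements are loxodromic and WPD on the curve graph, so Example~\ref{displacement} gives the next statement.

\begin{corollary}
Let $G$ be the mapping class group of a closed orientable surface of genus at least $2$, with any finite symmetric generating set. Then $G$ has purely exponential growth. The conclusions of Theorem~\ref{main} hold for every quasimorphism on $G$, and for displacement in the curve graph.
\end{corollary}

\section{Sharpness and scope}\label{scope}

The rate in Theorem~\ref{main} is optimal on every group to which it applies. Rounding an unbounded quasimorphism gives one with integer values. By Chebyshev's inequality, some value then has probability at least $cn^{-1/2}$ on $G_n$. So no continuous distribution function approximates its law to a better order.

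Some hypothesis on $G$ is needed.

\begin{example}
Let $G=F_2\times F_2$, generated by the standard generators of the two factors. On $G_n$, the length of the first coordinate, divided by $n$, is asymptotically uniform on $[0,1]$. A nonzero homomorphism from the first factor to $\Z$, divided by $\sqrt n$, therefore converges in law to a nontrivial mixture of normal laws with different variances. This mixture is not normal.
\end{example}

Two features of earlier work are not covered by Theorem~\ref{main}. For bicombable functions, \cite{CF} also shows that the limiting constants are algebraic, which cannot hold for a class closed under multiplication by real numbers. For groups with a suitable combing, \cite{GTT} treats displacement in every non-elementary action on a hyperbolic space, whereas Example~\ref{displacement} requires a WPD element. We have not proved a central limit theorem for such general actions of acylindrically hyperbolic groups.

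\end{document}
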